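# Parallel Work-Efficient Algorithms for Shortest Paths among Polygonal Obstacles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give parallel algorithms with near-linear work and polylogarithmic depth for shortest paths among polygonal obstacles in the plane. For $n$ vertices with integer coordinates in $[0,U]$, we compute all Euclidean distances from a source to within any additive error $\delta$, using $n\log^{O(1)}(nU/\delta)$ work and $\log^{O(1)}(nU/\delta)$ depth with high probability. For the rectilinear metric we compute an exact shortest-path tree within the same bounds. To our knowledge, no polylogarithmic-depth algorithm with subquadratic work was known for either problem. We introduce two techniques. Hub sampling shortcuts any sparse network drawn in the free space, however often its edges cross. Route tracing replaces the visibility graph by a sparse network that is refined as the distances converge.

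## 1 Introduction

Finding a shortest path that avoids polygonal obstacles is a basic problem in computational geometry, with applications in motion planning and wire routing. Sequentially it takes $O(n\log n)$ time, in both the Euclidean metric [10, 23] and the rectilinear ($L_1$) metric [18]. These algorithms propagate a wavefront one event at a time. Whether comparable work can be achieved in polylogarithmic depth has remained open.

Efficient parallel algorithms have long been known for simple polygons [9]. For rectangular obstacles in the $L_1$ metric, Atallah and Chen [3] achieve polylogarithmic depth with about $n^2$ work. For general obstacles one can reduce to a graph problem, but the Euclidean visibility graph may have $\Theta(n^2)$ edges. The $L_1$ graph of Clarkson, Kapoor and Vaidya [7] is sparse but not planar, so the planar algorithm of Klein and Subramanian [13] does not apply. On sparse graphs, exact algorithms with near-linear work have depth $n^{1/2+o(1)}$ [4, 19], and recent improvements concern denser graphs [2, 11]. Polylogarithmic depth is possible with $\tilde O(nm)$ work [15]. One can also run an approximate algorithm [1, 14] on a spanner [6], but the cost is then polynomial in the inverse of the error.

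In this paper we obtain near-linear work and polylogarithmic depth in both metrics (Theorems 4.1 and 5.1). Table 1 compares the bounds.

| | Metric | Work | Depth |
|---|---|---|---|
| Rectangular obstacles only [3] | $L_1$ | $\tilde O(n^2)$ | polylog |
| Graph of [7], solved by [4, 19] | $L_1$ | $\tilde O(n)$ | $n^{1/2+o(1)}$ |
| Graph of [7], solved by [15] | $L_1$ | $\tilde O(n^2)$ | polylog |
| Any use of the full visibility graph | Euclidean | $\Omega(n^2)$ | |
| **Our algorithm, exact** | $L_1$ | $\tilde O(n)$ | polylog |
| **Our algorithm, additive error $\delta$** | Euclidean | $\tilde O(n)$ | polylog |

*Table 1: Worst-case costs when $U$ and $1/\delta$ are polynomial in $n$.*

The first technique, *hub sampling*, applies to directed networks drawn in the free space. It finds a few edges, called hubs, such that every short walk meets one of them. A path may switch curves at a crossing, so hubs act like the separator paths of a planar graph. The algorithm only clusters the network and samples tree paths, and planarity enters only through the Hanani–Tutte theorem. The argument is related to the decomposition of Klein, Plotkin and Rao [12] and to Matoušek's separators for string graphs [16]. We combine it with Thorup's labels along directed paths [20], the vertex sampling of Ullman and Yannakakis [22], the scaling of Klein and Subramanian [13], and a variant of the smoothing of Rozhoň et al. [19]. This already solves the $L_1$ problem.

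The second technique, *route tracing*, handles the Euclidean metric. The hubs of one scaling phase show approximately where the relevant visibility edges of the next phase lie. We generate candidate routes near them and test the routes against the obstacles. Such tests are expensive for segments that cross each other. However, we show that a segment we need is never crossed steeply by another candidate, so it suffices to test non-crossing families.

Our algorithms are randomized, and their costs depend on $\log U$. For the Euclidean metric we compute distances to any requested number of bits, but we do not decide exact comparisons between sums of square roots. We have not optimized the logarithmic factors.

## 2 Preliminaries

### 2.1 Model and Definitions

**The problem.** The free space $F$ is a compact connected region bounded by disjoint simple polygons, whose edges we call *walls*. The set $P\subset F$ has $n$ points with integer coordinates in $[0,U]$, including all vertices of $F$ and the source $s$. Two points *see* each other if the segment between them lies in $F$. Let $d(u,v)$ be the length of a shortest path in $F$.

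In both metrics, a shortest path can be chosen to bend only at vertices. Hence $1\le d(u,v)\le\Delta:=2nU$ for distinct $u,v\in P$, and their $L_1$ distance is an integer.

**Costs.** We use a CRCW PRAM with unit-cost real arithmetic, including square roots. Let $\delta\le1/2$ and $L=\lceil\log_2(nU/\delta)\rceil$. We round only to $O(L)$ bits, which binary search can do. The notation $\tilde O$ hides factors $L^{O(1)}$, and *whp* means with probability $1-2^{-CL}$ for any desired constant $C$. Every procedure below has depth $\tilde O(1)$ and succeeds whp, so we state only its work.

**Networks.** A *curve* is a polygonal path in $F$, and its *size* is its number of segments. A *network* is a loopless directed multigraph whose nodes are located in $F$ and whose edges are curves between these locations. Edges may cross and overlap. The size of a walk or network is the total size of its edges. A *$k$-walk* is a directed walk with at most $k$ edges.

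**Potentials.** Let $\tau=4^{-L-1}$. A *potential* is a function $\varphi:P\to\mathbb R$ such that
$$\rho(u,v):=d(u,v)+\varphi(u)-\varphi(v)\ge\tau\qquad\text{for all distinct }u,v\in P.$$
Note that $\rho(u,v)\le2d(u,v)$. For the analysis only, we extend $\varphi$ to $F$ by $\varphi(x)=\min_{u\in P}(\varphi(u)+d(u,x))$, which is 1-Lipschitz with respect to $d$. The *reduced length* of a curve $\gamma$ from $x$ to $y$ is $\rho(\gamma)=\mathrm{len}(\gamma)+\varphi(x)-\varphi(y)$. It is nonnegative and additive under concatenation.

### 2.2 Building Blocks

**Low-diameter decomposition [17].** Given $\beta$ with $1/\beta=\tilde O(1)$, an undirected graph can be partitioned in near-linear work so that each edge is cut with probability $O(\beta)$. Whp, every cluster is spanned by a rooted tree of depth $O(L/\beta)$.

**The Hanani–Tutte theorem [21].** Every drawing of $K_{3,3}$ has two vertex-disjoint edges that cross an odd number of times. Only vertex-disjoint edges need to be in general position, since other overlaps can be perturbed away.

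**Bridging.** To *bridge* $m$ nodes on a segment in $F$, we build a balanced search tree on them and join each node to its ancestors in both directions. This adds $O(m\log m)$ edges and connects any two nodes by a straight 2-walk.

**Lemma 2.1.** *Given $m$ red and blue segments, possibly half-open, with no proper crossing between segments of the same color, we can find the first blue segment hit by each directed red segment in $\tilde O(m)$ work.*

*Proof.* A hereditary segment tree [5] partitions the intersecting red–blue pairs into bicliques of total size $\tilde O(m)$. It is built by sorting and binary searches, which parallelize. For each red segment, sample a blue segment that meets it, and cut the red segment just before that point. With constant probability this halves the number of blue segments that it meets. Repeat $O(L)$ times. ∎

A compact convex body $K$ is *clear from* $m\in F\cap\operatorname{int}K$ if $m$ sees no point of $P$ in $\operatorname{int}K$. Let $R(K)$ be the closure of the component of $F\cap\operatorname{int}K$ containing $m$. It contains every point of $K$ that $m$ sees.

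**Lemma 2.2.** *If $K$ is clear, then $R(K)$ is convex. It is obtained from $K$ by removing disjoint caps, each cut off by a wall that crosses $\operatorname{int}K$ completely.*

*Proof.* If the component contained a vertex, then the first segment of a taut path to it inside the component would end at a vertex seen by $m$. So it contains no vertex, and every wall meeting it is a chord of $K$. These chords are disjoint in $\operatorname{int}K$, and the component is the part of $\operatorname{int}K$ on the free side of all of them. ∎

## 3 General Techniques for Drawn Networks

This section applies to both metrics. We show how to compute distances given sparse networks that approximately preserve reduced lengths.

### 3.1 Hub Sampling

**Meeting tests.** We first make every edge a simple curve, without increasing its length or size. To do so we recurse on its two halves, and join them at the first point of the first half that lies on the second (Lemma 2.1). We then symbolically perturb all nodes and bends into general position [8].

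Two edges *meet* if they share a node or their perturbed curves cross an odd number of times. In either case the unperturbed curves have a common point.

Let $\mathrm{cr}$ count crossings, and let $e^\uparrow$ be the two upward rays from the ends of a curve $e$. Closed curves cross an even number of times, so
$$\mathrm{cr}(e,Q)\equiv\mathrm{cr}(e,Q^\uparrow)+\mathrm{cr}(e^\uparrow,Q)+\#\{\text{ends of }Q\text{ horizontally between the ends of }e\}\pmod2 .$$
Since $Q$ is simple, a segment tree on $Q$ evaluates this in $\tilde O(1)$ work when $e$ is a segment. Applying it to each segment of an edge $e$ decides whether $e$ meets $Q$. A binary search over subcurves of $Q$ then finds a common point. After near-linear preprocessing of $Q$, the test costs $\tilde O(\mathrm{size}(e))$.

**The algorithm.** Let $G$ be a network with node set $V$, and let $k=\tilde O(1)$. A *trial* ignores directions and runs $2\lceil\log_2|V|\rceil+1$ rounds. Each round does the following.

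1. Decompose the current graph with $\beta=1/(CkL)$, for a large constant $C$, and delete the cut edges. Let $\Lambda=O(L/\beta)$ bound the tree depths.
2. In each cluster $X$, sample $\Theta(\Lambda L)$ nodes uniformly. The edges on their tree paths to the root are the *hubs* of $X$. Record $(X,Q)$ for each hub $Q$, where $X$ includes its current edges.
3. Delete every edge of $X$ that meets a hub of $X$.

We run $\Theta(kL)$ independent trials.

**Lemma 3.1.** *The algorithm takes $\tilde O(\mathrm{size}(G))$ work, and each node belongs to $X$ for $\tilde O(1)$ recorded pairs $(X,Q)$. Every nonempty $k$-walk has a recorded pair $(X,Q)$ such that the walk lies in $X$ and one of its edges meets $Q$.*

*Proof.* The first two claims follow from the description. Call an edge of a cluster $X$ *heavy* if it meets the root paths of more than $|X|/(100\Lambda)$ nodes of $X$. Whp, step 3 always deletes all heavy edges.

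Let $X_1\supseteq X_2\supseteq X_3$ be clusters of three consecutive rounds, where $X_3$ has an edge. We claim that $|X_3|\le|X_1|/2$. Suppose not. Let $r_i$ be the root of $X_i$, and let $\pi_i(a)$ be the root path of $a$ in $X_i$.

Every edge at $r_i$ is heavy, so $r_1\notin X_2$ and $r_2\notin X_3$. An edge surviving in $X_1$ is not heavy, but it meets the root path of one of its own endpoints. Hence $|X_1|\ge100\Lambda$ and $|X_3|>50$.

Choose $a_1,a_2,a_3$ independently and uniformly from $X_3$. The probability that two of $a_1,a_2,a_3,r_3$ coincide is at most $6/50$. Now let $i<j$ and $p\ne q$. The path $\pi_j(a_q)$ has at most $\Lambda$ edges, none heavy in $X_i$. So it meets $\pi_i(a_p)$ with probability at most
$$\Lambda\cdot\frac{|X_i|}{100\Lambda\,|X_3|}\le\frac1{50}.$$
There are 18 such events, so for some choice none of the bad events occurs. The nine paths $\pi_i(a_p)$ then draw $K_{3,3}$ so that vertex-disjoint edges share no node and cross evenly. This contradicts the Hanani–Tutte theorem.

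By the claim, every trial deletes all edges. A fixed $k$-walk avoids all deletions of step 1 with probability at least $1/2$. In that case, the round in which it first loses an edge records the required pair. A union bound over the $2^{O(kL)}$ walks finishes the proof. ∎

### 3.2 Two-Hop Labels

We now shortcut walks through hubs. Fix a potential and a set $T\subseteq P$ of *terminals* among the nodes of $G$. A *label* is an edge from a terminal to a new node, or from a new node to a terminal.

**Lemma 3.2.** *Let $k,1/\varepsilon=\tilde O(1)$ and $h\ge1$. There is a network with $\tilde O(1)$ labels per terminal with the following property. For every $k$-walk $W$ of $G$ between distinct terminals, with $\rho(W)\le4\Delta$ and size at most $h$, it has a 2-walk $W'$ with the same ends and*
$$\rho(W')\le(1+\varepsilon)\rho(W),\qquad\mathrm{size}(W')\le\mathrm{size}(W)+\varepsilon h+3.$$
*The node locations and label lengths take $\tilde O(\mathrm{size}(G)+|T|)$ work. Writing out the curves takes a further $\tilde O(|T|h)$.*

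*Proof.* Discard all edges of size greater than $h$. We treat each power of two $c\in[\tau,8\Delta]$ separately, and handle the walks with $c/2<\rho(W)\le c$.

*Estimating the potential.* Let $\varphi^+(x)$ be the minimum of $\varphi(u)+\mathrm{len}(Y)$ over $k$-walks $Y$ from a terminal $u$ to $x$. Let $\varphi^-(x)$ be the maximum of $\varphi(v)-\mathrm{len}(Y)$ over $k$-walks $Y$ from $x$ to a terminal $v$. Empty walks are allowed, and Bellman–Ford computes both values. We have $\varphi^-\le\varphi\le\varphi^+$, with equality at terminals.

Let $G_c$ consist of the edges $e=(x,y)$ with $\varphi^+(x)+\mathrm{len}(e)-\varphi^-(y)\le c$. It contains $W$. The left side is the sum of the nonnegative terms $\varphi^+(x)-\varphi(x)$, $\rho(e)$ and $\varphi(y)-\varphi^-(y)$, so each is at most $c$. Put $\psi(x)=\varphi^+(x)$ if $x$ is the tail of an edge of $G_c$, and $\psi(x)=\varphi^-(x)$ otherwise. Then $|\psi-\varphi|\le c$ on $G_c$.

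*Weights.* Apply Lemma 3.1 to $G_c$, and fix a pair $(X,Q)$. For a position $z$ on $Q$, let $\psi_Q(z)$ be $\psi$ at the tail of $Q$ plus the length of $Q$ up to $z$. Let $i(z)$ be the index of the segment containing $z$. Then $|\psi_Q(z)-\varphi(z)|\le2c$.

Give each edge $e=(x,y)$ of $X$ the weight vector $(\mathrm{len}(e)+\psi(x)-\psi(y),\ \mathrm{size}(e))$. If $e$ meets $Q$, also split it at a common point $z$ into $e^-$ and $e^+$, with weights
$$\big(\mathrm{len}(e^-)+\psi(x)-\psi_Q(z),\ \mathrm{size}(e^-)-i(z)\big),\qquad\big(\mathrm{len}(e^+)+\psi_Q(z)-\psi(y),\ \mathrm{size}(e^+)+i(z)\big).$$
The two coordinates have absolute values $O(c)$ and $O(h)$. Round them up to multiples of $\varepsilon c/(4k)$ and $\varepsilon h/(2k)$, respectively.

*Labels.* An *approach* is a $(k-1)$-walk in $X$ followed by some $e^-$. A *departure* is some $e^+$ followed by a $(k-1)$-walk in $X$. The *signature* of either is its number of pieces together with its total rounded weight. There are $\tilde O(1)$ signatures.

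By $k$ rounds of dynamic programming, find for each node and signature the approach from that node that ends earliest on $Q$. Likewise find the departure to that node that starts latest.

Build a balanced search tree on the positions found for terminals, with a new node for each position. An approach from $u$ ending at $z$ gives a label from $u$ to each ancestor $m\ge z$ of $z$, including $z$ itself, by continuing along $Q$. Departures give labels symmetrically.

*Correctness.* For some pair $(X,Q)$, the walk $W$ splits at a position $z$ into an approach and a departure. Their unrounded weights sum to at most $(\rho(W),\mathrm{size}(W)+1)$. The stored approach and departure with the same signatures end at $z_1\le z$ and start at $z_2\ge z$. Their unrounded weights sum to at most $(\varepsilon c/2,\varepsilon h)$ more.

Let $W'$ pass through the lowest common ancestor of $z_1$ and $z_2$. The $\psi$ terms telescope, so $\rho(W')$ is the first coordinate of that sum. The two pieces along $Q$ have $i(z_2)-i(z_1)+2$ segments, so $\mathrm{size}(W')$ is at most the second coordinate plus 2. ∎

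### 3.3 Hop Doubling

A *leg* is a 4-walk between points of $P$ of size at most $L_0$, where $4\le L_0=O(L)$.

**Definition 3.1.** An *$\alpha$-skeleton* for $\varphi$ is a network of size $\tilde O(n)$ in which any distinct $u,v\in P$ are joined by a concatenation of legs with reduced length at most $\alpha\rho(u,v)$. An *$\alpha$-hopset* is defined in the same way, with the concatenation replaced by a $B$-walk, where $B=O(L^2)$.

To turn a skeleton $G_0$ into a hopset, set $J=\lceil\log_2n\rceil$, $\kappa=\Theta(L)$, $\varepsilon'=\varepsilon/(8J\kappa)$ and $T_0=P$. For $j=1,\dots,J$, let $T_j$ keep each point of $T_{j-1}$ with probability $1/2$. Obtain $G_j$ by applying Lemma 3.2 to $G_{j-1}$ with terminals $T_j$, accuracy $\varepsilon'$, $k=8\kappa$, and size bound $h_j=2^{j+1}\kappa L_0$. Output the union of all $G_j$.

**Lemma 3.3.** *Given an $\alpha$-skeleton with $\alpha\le3/2$, and $\varepsilon\le1/4$ with $1/\varepsilon=\tilde O(1)$, this computes a $(1+\varepsilon)\alpha$-hopset in $\tilde O(n)$ work.*

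*Proof.* Whp $|T_j|=O(n/2^j+L)$, so $|T_j|h_j=\tilde O(n)$. This bounds the size and the work.

Before sampling, fix a concatenation of legs for each pair. Call the ends of its legs *junctions*. Removing closed subwalks makes the junctions distinct. A *$j$-gap* is the part between consecutive junctions in $T_j$. Whp, for all $i<j$, any $2^{j-i}\kappa$ consecutive junctions in $T_i$ include one in $T_j$. So a $j$-gap contains at most $2^{j-i}\kappa$ $i$-gaps.

Inductively, we replace each $j$-gap by a 2-walk of $G_j$. Concatenating the replacements of its $(j-1)$-gaps gives an $8\kappa$-walk of $G_{j-1}$, of size at most
$$2^j\kappa L_0+\sum_{1\le i<j}2^{j-i}\kappa(\varepsilon'h_i+3)\le h_j.$$
Its reduced length is at most $(1+\varepsilon')^{j-1}$ times that of the gap, hence at most $4\Delta$. So Lemma 3.2 applies, and the total loss is $(1+\varepsilon')^J\le1+\varepsilon$.

The gaps not contained in a gap of the next level partition the walk. For $j<J$, they lie before the first or after the last junction in $T_{j+1}$, so there are $O(\kappa)$ of them. At level $J$ there are at most $|T_J|=O(L)$. This gives $O(L^2)$ edges. ∎

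### 3.4 Scaling

Approximate distances need not satisfy the triangle inequality, so we smooth them before changing the potential. Let $N=3L+6$, $\theta=1/(8N)$ and $\varepsilon_0=\theta/4$.

**Lemma 3.4.** *Suppose $\rho\ge4\tau$ on distinct pairs. Given a $(1+\varepsilon_0)$-hopset, we can compute in $\tilde O(n)$ work a potential $\varphi'$ with $\varphi'(s)=\varphi(s)$ and*
$$\rho'(u,v)\ge\rho(u,v)/4,\qquad\rho'(s,v)\le\rho(s,v)/2\qquad\text{for all }u,v\in P.$$

*Proof.* Let $\tilde\rho(u,v)$ be the least reduced length of a $B$-walk in the hopset, so $\rho\le\tilde\rho\le(1+\varepsilon_0)\rho$. Put $b_i=1+2i\theta$ and $a_i=b_i+\theta$, and define
$$f_0(v)=\tilde\rho(s,v),\qquad f_{i+1}(v)=\min_{u\in P}\big(f_i(u)+a_i\tilde\rho(u,v)\big).$$
Each function takes $B$ rounds of Bellman–Ford. By induction, $f_i(s)=0$ and $f_i(v)\ge\rho(s,v)$. We claim that, with $\nu_i=4\Delta/2^i$,
$$f_i(v)-f_i(u)\le b_i\rho(u,v)+\nu_i.$$

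This is clear for $i=0$. Let $w$ attain the minimum defining $f_{i+1}(u)$. Then
$$f_i(w)+a_i\rho(w,u)\le f_{i+1}(u)\le f_i(u)\le f_i(w)+b_i\rho(w,u)+\nu_i,$$
so $\rho(w,u)\le\nu_i/\theta$. Therefore
$$f_{i+1}(v)\le f_i(w)+a_i(1+\varepsilon_0)\big(\rho(w,u)+\rho(u,v)\big)\le f_{i+1}(u)+a_i\varepsilon_0\nu_i/\theta+a_i(1+\varepsilon_0)\rho(u,v).$$
Since $a_i\le2$, the claim follows for $i+1$.

Finally, $b_N=5/4$ and $\nu_N\le\tau/4$, so $f_N(v)-f_N(u)\le\frac32\rho(u,v)$. Take $\varphi'=\varphi+f_N/2$. ∎

Starting from $\varphi=0$, we can run $L+1$ such *phases*, since $\rho\ge4^{-t}$ after $t$ of them. At the end,
$$0\le d(s,v)-\varphi(v)\le\Delta/2^{L+1}\le\delta\qquad\text{for all }v\in P.\tag{1}$$
From now on let $\varepsilon=\varepsilon_0/3$. By Lemma 3.3, it remains to supply a $(1+\varepsilon)$-skeleton in each phase.

## 4 Rectilinear Shortest Paths

For the $L_1$ metric, one skeleton serves all phases. It is the graph of Clarkson, Kapoor and Vaidya [7] with bridging added.

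**The network.** The *reach* of a point in an axis direction is the longest segment from it in that direction that lies in $F$ and has no vertex in its relative interior. All edges below are added in both directions.

1. Join each $p\in P$ to the ends of its four reaches. On each wall, bridge these ends and the points of $P$ that lie on it.
2. Build a balanced search tree on the first coordinates of $P$, and regard each tree node as a vertical line. Join $p$ to its horizontal projection on each line of its search path that one of its reaches meets.
3. On each such line, call consecutive projections *linked* if the upward reach of the lower one contains the upper one. Bridge each maximal linked run.

By Lemma 2.1, this takes $\tilde O(n)$ work.

**Lemma 4.1.** *In the $L_1$ metric, this network is a 1-skeleton for every potential.*

*Proof.* It suffices to join distinct $p,q\in P$ that see each other by legs of total length $\|p-q\|_1$. Let $K$ be their bounding box. If another point of $P$ in $K$ sees both, we split there and use induction on the length. Assume there is no such point.

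Suppose first that $K\subseteq F$, which includes the case that $K$ is a segment. The lowest common ancestor of the first coordinates of $p$ and $q$ gives a line meeting $K$. Their projections on this line lie in one linked run, which gives a monotone leg.

Otherwise, we claim that $K$ is clear from the midpoint $m$ of $pq$. If not, grow a parallelogram with diagonal $pq$ from that segment toward $K$. Stop when it first contains a point of $P\cap\operatorname{int}K$ seen by $m$. By Lemma 2.2, or directly if it lies on $pq$, this point sees both $p$ and $q$, a contradiction.

Thus $R(K)$ is convex and contains no point of $P$ other than $p$ and $q$. Since $R(K)\neq K$, some wall cuts off one of the other two corners. The reaches of $p$ and $q$ toward that corner end on this wall. Following the wall between them gives a monotone leg. ∎

We run the phases with $\delta=1/2$. By (1), $d(s,v)=\lceil\varphi(v)\rceil$. We then run four rounds of Bellman–Ford in the skeleton, starting from all points of $P$ with their exact distances. Each node keeps its two best distinct origins. This gives every $v\ne s$ the last leg of a shortest path, starting at a point strictly closer to $s$. We obtain the following theorem.

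**Theorem 4.1.** *Exact $L_1$ distances and a shortest-path tree from $s$ to all points of $P$ can be computed in $n\log^{O(1)}(nU)$ work and $\log^{O(1)}(nU)$ depth whp.*

## 5 Euclidean Shortest Paths

We now build a new skeleton in each phase. Let $\eta=\Theta(\varepsilon/L)$ be a sufficiently small power of two. Constants in $O(\cdot)$, $\Omega(\cdot)$ and $\Theta(\cdot)$ do not depend on $\eta$, and we may assume $\eta$ is small compared with all of them.

We use one elementary fact. Let a curve from $p$ to $p'$ have length at most $|pp'|+c$. Let $w$ be a point on it, and let $w^*$ be the point of the segment $pp'$ nearest to $w$. Since $|wp'|\ge|w^*p'|$, we have $|pw|\le|pw^*|+c$, and symmetrically for $p'$. Hence
$$|ww^*|^2\le c\,\big(2\min(|pw^*|,|w^*p'|)+c\big).\tag{2}$$

### 5.1 Guides

A *guide* for $\varphi$ is a network with $\tilde O(1)$ labels per point of $P$, such that any distinct $x,y\in P$ that see each other are joined by a 2-walk of length at most $|xy|+\rho(x,y)$. We store only its node locations and label lengths.

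We obtain guides by applying Lemma 3.2 to a hopset, with $T=P$, $k=B$, and $h$ equal to $B$ times the size of the hopset. This takes $\tilde O(n)$ work, because the curves are not written out.

For $\varphi=0$, the network of Section 4 is a Euclidean $\sqrt2$-skeleton. The resulting labels have stretch $(1+\varepsilon)^2\sqrt2\le2$, so they form a guide. In later phases we use the hopset of the previous phase. The excess length is then at most
$$((1+\varepsilon)^3-1)\rho_{\rm old}\le\rho_{\rm old}/4\le\rho.$$
So it suffices to construct a $(1+\varepsilon)$-skeleton from a guide.

### 5.2 Open Pairs

We first reduce to segments that have free room beside them.

**Definition 5.1.** A pair $x,y\in P$ is *$\xi$-open* if $x,y\in R(K)$ for a clear, strictly convex body $K$, and each endpoint has a *roomy side* of the line $xy$ with the following property. For every point $q$ of $xy$ at distance $\lambda\in[10^4\xi,\,0.6|xy|]$ from that endpoint, the half-disk on that side with center $q$ and radius $\sqrt{\xi\lambda}/4$ lies in $\operatorname{int}K$.

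**Lemma 5.1.** *Let $u,v\in P$ see each other, let $\ell=|uv|$, and let $0<\xi\le\ell/1000$. There are $x,y\in P$ with*
$$d(u,x),\,d(y,v)\le0.9\ell,\qquad d(u,x)+|xy|+d(y,v)\le\ell+3\xi,$$
*such that either $x=y$, or the pair is $\xi$-open and $|xy|\ge3\ell/4$.*

*Proof.* Use coordinates $(t,h)$ with $u=(0,0)$ and $v=(\ell,0)$. Let $S$ be the set of points of $P$ seen from the midpoint $m$. Define
$$K(a,b)=\{(t,h):h^2\le2\xi\min(t-a,\,b-t)\}.$$
For a point $w$, put $w^\pm=t_w\pm h_w^2/(2\xi)$. Then $w\in K(a,b)$ exactly when $a\le w^-$ and $w^+\le b$.

Suppose $0\le a<\ell/2<b\le\ell$, the body $K(a,b)$ is clear from $m$, and $w\in S\cap K(a,b)$. By Lemma 2.2, $w$ sees $(a,0)$ and $(b,0)$. So
$$d(u,w)\le t_w+\xi,\qquad d(w,v)\le\ell-t_w+\xi.\tag{3}$$
If $t_w\in[\ell/8,7\ell/8]$, we may take $x=y=w$.

If $K(\ell/4,3\ell/4)$ is not clear, then either $m\in P$, or shrinking $[a,b]$ symmetrically until the body becomes clear gives such a point $w$. In both cases we are done.

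Otherwise, let $x\in S$ maximize $a=x^-$ subject to $x^+<3\ell/4$. Then let $y\in S$ minimize $b=y^+$ subject to $y^->a$. The points $u$ and $v$ are candidates, so $a\in[0,\ell/4]$ and $b\in[3\ell/4,\ell]$. The body $K=K(a,b)$ is clear and contains $x$ and $y$. Also $t_x\le\ell/2$ and $t_y\ge3\ell/8$.

We are done unless $t_x<\ell/8$ and $t_y>7\ell/8$. In that case $|h_x|,|h_y|\le\sqrt{\xi\ell}/2$, so $|xy|\le t_y-t_x+\xi$. Together with (3), this gives the length bounds.

To check openness at $x$, assume $h_x\ge0$. Consider the point of $xy$ at distance $\lambda'\le0.61|xy|$ from $x$. Its height is at least
$$-\frac{\lambda'}{|xy|}\cdot\frac{\sqrt{\xi\ell}}2\ge-0.46\sqrt{\xi\lambda'},$$
while the half-width of $K$ there is at least $1.07\sqrt{\xi\lambda'}$. So $K$ extends at least $0.6\sqrt{\xi\lambda'}$ below it. The required half-disk has radius at most $\lambda/400$, so it lies below points with $\lambda'$ within one percent of $\lambda$. Hence it lies in $\operatorname{int}K$. The case of $y$ is symmetric. ∎

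### 5.3 Routes

We next generate candidate polylines from the guide, ignoring the obstacles. We use the input coordinates $(t,h)$, and repeat the construction with the axes exchanged. We try all powers of two $c\in[\tau,16\Delta]$ and $r\in[c/64,\Delta]$. Put $\xi=\eta c$, and let $g(\lambda)$ be the largest power of two that is at most $\eta^2\sqrt{c\lambda}$. Below, $C$ is a sufficiently large absolute constant.

**Active labels.** A label joining $u\in P$ and a node $z$ is *straight* if its length is at most $|uz|+c$. It is *active* if it is straight and has a *partner*. A partner is a straight label joining $z$ and some $v\in P$, such that the two labels form a walk of reduced length at most $c$. When $r\ge c/\eta$, we also require that $|uz|,|zv|\ge r$ and that the polyline $uzv$ turns by at most $C\sqrt{c/r}$.

Sorting the labels at each node by angle and using range minima identifies the active labels in $\tilde O(n)$ work.

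**Targets.** A *target* of an active label is a point $z'=(t',h')$ satisfying these conditions:

- $t'$ is a multiple of $r/128$, and $h'$ is a multiple of $g(r)$.
- $|t'-t_u|\ge r/4$, and $uz'$ has slope in $[-2,2]$.
- If $r<c/\eta$, then $|zz'|\le Cr$.
- If $r\ge c/\eta$, then $|zz'|\le r/20$ and $z'$ is within $C\sqrt{cr}$ of the line $uz$.

Each label has $\tilde O(1)$ targets.

**Routes.** For a target $z'$, define
$$\mu(t)=\min(|t-t_u|,\ |t-t'|+r).$$
Divide the range between $t_u$ and $t'$ into maximal dyadic intervals whose length is at most $\mu/100$ throughout the interval. Each has length $\Theta(\mu)$, and $t'$ is a breakpoint. Let $t_1,\dots,t_M=t'$ be the breakpoints at distance at least $10^5\xi$ from $t_u$. Then $M=O(L)$.

Set $p_M=z'$. For $i<M$, place $p_i$ on the line $t=t_i$ at vertical offset $\pm\eta\sqrt{c\mu(t_i)}$ from the line $uz'$. Round its height to a multiple of $g(\lambda)$, where $\lambda$ is the length of the longer adjacent interval. We try every sign sequence that changes at most once.

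The *route* leaves $u$ with the slope of $up_1$ rounded to a multiple of $\eta$. On reaching $t=t_1$ it moves vertically to $p_1$, and then visits $p_2,\dots,p_M$. Each *slab segment* $p_ip_{i+1}$ spans a dyadic slab of some width $\lambda$. Its slope is $O(1)$ and is a multiple of $g(\lambda)/\lambda$. There are $\tilde O(n)$ routes in total.

**Lemma 5.2.** *Let $x,y$ be $\xi$-open with body $K$, with $\rho(x,y)\le c/2$ and $|xy|\ge c/22$, and with slope in $[-1,1]$. There are routes from $x$ and from $y$ to a common target such that:*

1. *apart from $x$ and $y$, they lie in $\operatorname{int}K$;*
2. *their total length is $|xy|+O(\xi)$;*
3. *each of their slab segments, of width $\lambda$, is within $O(\eta\sqrt{c\lambda})$ of $xy$ and at horizontal distance at least $50\lambda$ from $x$ and $y$.*

*Proof.* Let the guide's 2-walk for $x,y$ pass through $z$. Both labels are straight, and the walk has reduced length at most $c$. Let $q$ be the point of $xy$ nearest to $z$, and put
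$$r^*=\max\big(\min(|xq|,|qy|),\ c/64\big)\le|xy|/2.$$
Let $r$ be the largest power of two that is at most $r^*$. Let $q'$ be the point of $xy$ at distance $r^*$ from the endpoint nearer to $q$.

Choose $t'$ by rounding the first coordinate of $q'$ to the nearest multiple of $r/128$. Choose $h'$ so that $z'$ is within $g(r)$ of $xy$, on the roomy side of the nearer endpoint.

By (2), $|zq|=O(\sqrt{cr})$, so $|zz'|=O(r)$. If $r\ge c/\eta$, then $q'=q$ and $|xz|,|zy|\ge r$, and both $xz$ and $zy$ make an angle $O(\sqrt{c/r})$ with $xy$. In either case, both labels are active and $z'$ is a target of both.

The horizontal distance from $z'$ to each endpoint is at least $0.7r$. So on either route, position $t$ is at horizontal distance at least $\mu(t)/2$ from both endpoints. For $u\in\{x,y\}$, the offset of the line $uz'$ from $xy$ at $t$ is at most
$$g(r)\min(1,\,2|t-t_u|/r)=O\big(\eta^2\sqrt{c\mu(t)}\big).$$
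Choose each sign toward the roomy side of the nearer endpoint. Then $p_i$ lies on that side, at offset $(1\pm O(\eta))\,\eta\sqrt{c\mu(t_i)}$. This proves property 3.

The half-disk of Definition 5.1 at $t_i$ has radius $\Omega(\sqrt{\eta c\mu(t_i)})$, so it contains $p_i$. The first bend is within $O(\eta\xi)$ of $p_1$, whose offset is $\Theta(\sqrt\eta\,\xi)$, so it lies in the same half-disk. Convexity gives property 1.

Each slab segment exceeds its projection on $xy$ by $O(\eta^2c)$. The two initial segments of each route have length $O(\xi)$. Since $L\eta^2c\le\xi$, property 2 follows. ∎

### 5.4 Removing Crossings

To apply Lemma 2.1 we need non-crossing families. We group slab segments into *classes* by the choice of axes, by $c$, by the width $\lambda$, and by the residue modulo $\eta^{-4}$ of the slope in units of $g(\lambda)/\lambda$. Identical segments are merged. The two initial segments of each route are grouped by slope. There are $\tilde O(1)$ classes.

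We *discard* every slab segment that intersects a different segment of its class in the same slab. Sorting by left endpoints and taking prefix and suffix extrema of right endpoints finds all such segments. Afterwards no class has a proper crossing.

We must show that the routes of Lemma 5.2 survive. We first show that every wide slab segment has an actual curve in $F$ running beside it.

**Lemma 5.3.** *Let $e$ be a slab segment of any route, of width $\lambda\ge c/\eta^3$. Some curve of reduced length at most $c$ crosses the concentric slab of width $3\lambda$ while staying within $O(\sqrt{c\lambda})$ of the line through $e$.*

*Proof.* Let the route come from a label joining $u$ and $z$, with target $z'$. On the tripled slab, $\mu=\Theta(\lambda)$.

The lines $uz$ and $uz'$ have slope $O(1)$ and are within $O(\sqrt{c\lambda})$ of each other over this slab. If $r<c/\eta$, this holds because $|zz'|=O(c/\eta)$ and $|uz'|\ge100\lambda$. Otherwise their separation grows linearly from zero at $u$ to $O(\sqrt{cr})$ at $z'$, and we use $|t'-t_u|\ge r/4$ and $\mu(t)\ge\min(|t-t_u|,r)$. The line through $e$ is within $O(\eta\sqrt{c\lambda})$ of $uz'$ there. So it suffices to stay near the line $uz$.

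The tripled slab is within horizontal distance $O(\lambda)$ of $u$ or $z$. By (2), the part of the label's curve inside it is within $O(\sqrt{c\lambda})$ of $uz$. If the tripled slab separates $u$ from $z$, we are done.

Otherwise it reaches $z$, which forces $r\ge c/\eta$ and $\lambda=\Theta(r)$. It extends less than $r/10$ beyond $z$, while the partner ends at horizontal distance at least $r/3$ beyond $z$. So the walk formed by the two labels crosses it. By (2) and the bound on the turning angle, the partner also stays within $O(\sqrt{cr})$ of the line $uz$ inside the slab. In both cases we use part of a walk of reduced length at most $c$. ∎

**Lemma 5.4.** *No segment of the routes in Lemma 5.2 is discarded.*

*Proof.* Let $e$ be such a segment, of width $\lambda$. If $\lambda<c/\eta^3$, all slopes are $O(\eta^{-3.5})$ units. So segments of the same class are parallel, and none is discarded.

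Let $\lambda\ge c/\eta^3$, and suppose another segment $e'$ of the class meets $e$ at coordinate $t^*$. Their slopes differ by $\Omega(\eta^{-2}\sqrt{c/\lambda})$. By property 3, the slope of $e'$ differs from that of $xy$ by the same order.

Let $\gamma$ be the curve given by Lemma 5.3 for $e'$, and put $w=\sqrt{\xi\lambda}\le\eta^2\lambda$. Outside a window $|t-t^*|=O(\eta^2\lambda)$, the curve $\gamma$ is farther than $w$ from the line $xy$. It is on opposite sides of that line to the left and right of the window.

Consider the strip of width $w$ along $xy$, on the roomy side of the nearer endpoint. A subcurve $\gamma'$ crosses this strip within the window. By openness, this part of the strip lies in $\operatorname{int}K$. Since $\gamma'$ lies in $F$ and touches $xy$, it lies in $R(K)$.

Every point $p$ of $\gamma'$ therefore sees $x$ and $y$. Let $a(p)$ be its coordinate along $xy$, measured from $x$. We have $\varphi(y)-|py|\le\varphi(p)\le\varphi(x)+|xp|$. Using $w^2/\lambda=\xi$ and $\rho(x,y)\le c$, this gives
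$$a(p)-c-\xi\le\varphi(p)-\varphi(x)\le a(p)+\xi.$$
The ends of $\gamma'$ differ by $w$ across $xy$ and by some $D=O(\eta^2\lambda)$ along it. Hence
$$\rho(\gamma')\ge\sqrt{D^2+w^2}-D-c-2\xi=\Omega\!\left(\frac{w^2}{\eta^2\lambda}\right)-c-2\xi=\Omega(c/\eta).$$
This contradicts $\rho(\gamma)\le c$. ∎

### 5.5 Tracing the Routes

We turn each route into a curve in $F$ using two moves.

- A *shot* is allowed if the route continues into the interior of $F$ and its current segment was not discarded. It follows that segment to its end or to the first wall.
- A *slide* starts on a wall and follows it to the last point of the route that lies on this wall.

A shot that hits a wall is followed by a slide on that wall. Tracing stops when no shot is allowed, or when $M+1$ shots and their slides have been made. We trace each route once starting with a shot, and once starting with a slide on each wall containing its origin $u$.

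Every point reached between moves becomes a node, joined to $u$ in both directions by the curve traced so far. We identify nodes with the same location, and bridge the nodes on each wall, including the points of $P$. Call the resulting network $H$.

All edges of $H$ lie in $F$. We advance all routes together, using Lemma 2.1 once per class for each shot. So $H$ has size $\tilde O(n)$ and takes $\tilde O(n)$ work.

**Lemma 5.5.** *$H$ is a $(1+\varepsilon)$-skeleton.*

*Proof.* We first show that a pair $x,y$ as in Lemma 5.2 is joined by a leg of length $|xy|+O(\xi)$. Its routes lie in $K$, and by Lemma 5.4 they are intact.

By Lemma 2.2, a route can leave $R(K)$ only by entering a cap, and can return only through the wall of that cap. If the route begins in a cap or along a wall, take the tracing that starts by sliding on that wall. Otherwise take the one that starts with a shot. The traced curve stays in $R(K)$ and uses at most one shot per segment. Each slide replaces a part of the route by a straight segment.

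If the common target $z'$ lies in $R(K)$, both curves reach it. Otherwise $z'$ lies in a unique cap, and both curves reach the wall of that cap, where bridging connects them. In both cases we get a 4-walk of size $O(L)$ that is no longer than the two routes together.

Now take a shortest path between two points of $P$. It consists of segments $uv$ whose ends are in $P$. For each segment, let $c$ be the power of two in $[4\rho(u,v),8\rho(u,v))$, and apply Lemma 5.1 with $\xi=\eta c$. If $x\ne y$, then
$$\rho(x,y)\le\rho(u,v)+3\xi\le c/2,\qquad|xy|\ge3|uv|/4\ge c/22.$$
So the pair has a leg, for one of the two choices of axes.

Replace $uv$ by a shortest path from $u$ to $x$, this leg if $x\ne y$, and a shortest path from $y$ to $v$. The reduced length grows by $O(\xi)=O(\eta)\rho(u,v)$, and every new segment outside the leg has length at most $0.9|uv|$.

Repeat on all segments not yet in legs. Points of $P$ are at distance at least 1, so only legs remain after $O(L)$ rounds. The reduced length has grown by a factor $(1+O(\eta))^{O(L)}\le1+\varepsilon$. ∎

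Each phase builds a guide, a skeleton, a hopset and the next potential in $\tilde O(n)$ work. After $L+1$ phases, (1) gives the distances. We then build one more hopset and run $B$ rounds of Bellman–Ford from $s$. For each $v$, this finds a walk of length at most $d(s,v)+\varepsilon_0\rho(s,v)\le d(s,v)+\delta$. This proves our main theorem.

**Theorem 5.1.** *For any $0<\delta\le1/2$, the Euclidean distances from $s$ to all points of $P$ can be computed to within additive error $\delta$ in $n\log^{O(1)}(nU/\delta)$ work and $\log^{O(1)}(nU/\delta)$ depth whp. Within the same bounds we can output, for any given $v\in P$, a path in $F$ of length at most $d(s,v)+\delta$.*

## 6 Conclusions

We showed that shortest paths among polygonal obstacles can be computed in near-linear work and polylogarithmic depth, exactly in the $L_1$ metric and to any precision in the Euclidean metric. Hub sampling gives shortcuts for networks with arbitrarily many crossings, and route tracing keeps the Euclidean network sparse as the precision increases. It remains open to remove the randomization and the dependence on $\log U$, and to construct the full shortest-path map within these bounds.
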